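\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathbf W}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title{The order of the free commutative kei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Niebrzydowski and Przytycki asked for the orders of the universal Burnside keis $\bar Q(k,n)$ and showed that $\bar Q(4,3)$ has $81$ elements. We answer their question for $n=3$ and any number of generators: $\bar Q(k+1,3)$ has $3^{\delta(k)}$ elements, where $\delta(k)-k$ is the coefficient of $t^{k-3}$ in $(1+t)^k\prod_{i\ge1}(1-t^{2i})(1+t^{2i-1})^k$. This solves Manin's problem on the order of the free commutative Moufang loop of exponent $3$. We also obtain a faithful representation of these keis in an exterior algebra.
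\end{abstract}
\maketitle

\section{Introduction}

A kei \cite{Tak} is a set with a binary operation $*$ such that
\begin{enumerate}
\item[(i)] $a*a=a$,
\item[(ii)] $(a*b)*b=a$,
\item[(iii)] $(a*b)*c=(a*c)*(b*c)$.
\end{enumerate}
The universal Burnside kei $\bar Q(k,n)$ is free on $k$ generators among the keis with the identity $a=\ldots a*b*\ldots*a*b$, whose right side is a left normed word of length $n$. Imposing this identity on the kei of a link \cite{Joy} gives an invariant of $n$-moves, and $\bar Q(k,n)$ is its value on the trivial link of $k$ components. For $n=3$ the identity amounts to $a*b=b*a$.

\begin{problem}[\cite{N-P}]\label{prob}
Decide when $\bar Q(k,n)$ is finite, and find its order.
\end{problem}

Niebrzydowski and Przytycki \cite{N-P} proved that $|\bar Q(4,3)|=81$ and $|\bar Q(3,4)|=96$. For $n=3$ more is known in another language, since $\bar Q(k+1,3)$ is the free commutative Moufang loop of exponent $3$ on $k$ generators. By the theorem of Bruck and Slaby \cite{Bru} this loop is finite, of order $3^{\delta(k)}$ say, and Manin \cite{Man} asked for $\delta(k)$. Smith \cite{Smi} conjectured a formula involving Bessel functions, which is now known to fail at $k=7$.

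The closest earlier work is that of Grishkov and Shestakov \cite{G-S}, which also describes the contributions of B\'en\'eteau and Malbos. They obtain $\delta(k)=4,\,12,\,49,\,220$ for $k=3,4,5,6$. They also show that $\delta(7)$ is $1014$ if the loop embeds in a commutative alternative algebra and $1035$ if it does not, and they conjecture the latter.\footnote{We quote the arXiv version of \cite{G-S}. General embedding theorems for Moufang loops, which bear on this alternative, are asserted in the preprint \cite{San}. We do not use them.}

In this paper we find $\delta(k)$ for all $k$. We write $[t^j]f$ for the coefficient of $t^j$ in $f$.

\begin{theorem}\label{main}
For every $k\ge0$ the kei $\bar Q(k+1,3)$ has $3^{\delta(k)}$ elements, where
$$\delta(k)=k+[t^{k-3}]\;(1+t)^k\prod_{i\ge1}(1-t^{2i})(1+t^{2i-1})^k .$$
\end{theorem}

The first values are:
$$\begin{array}{c|ccccccccc}
k&2&3&4&5&6&7&8&9&10\\ \hline
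\delta(k)&2&4&12&49&220&1014&4760&22740&110226
\end{array}$$
This settles Problem \ref{prob} for $n=3$. We prove nothing about $n\ge4$.

As in \cite{G-S}, we bound the order from above by means of the graded ternary algebra of the loop, and from below by means of an alternative algebra of Shestakov \cite{She}. What is new is the evaluation of the lower bound for all $k$ (Section \ref{inv}) and the proof that the two bounds agree (Section \ref{proof}). Section \ref{inv} is modelled on the theory of invariant differential operators on the line in characteristic $0$; see \cite{F-F,K-K-M} and the recent paper \cite{D-M-S}. The change of root used in Section \ref{proof} comes from the theory of cyclic operads \cite{G-K}. No computer calculation is used.

\section{Commutative keis}

\subsection{Keis as loops}
Choose an element $e$ of a commutative kei. The product $xy=e*(x*y)$ makes the kei a commutative Moufang loop of exponent $3$ with identity $e$. Conversely, such a loop is a commutative kei under $x*y=(xy)^{-1}$, and the two constructions are mutually inverse (see \cite[Chapter I]{Man}). Taking one of the generators for $e$, we identify $\bar Q(k+1,3)$ with the free loop $M_k$ of this kind on $k$ generators.

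Let $M$ be a commutative Moufang loop of exponent $3$, with associator $(x,y,z)=(xy\cdot z)(x\cdot yz)^{-1}$ and lower central series $M^{(0)}=M$, $M^{(i+1)}=(M^{(i)},M,M)$. We need two classical facts (\cite[Chapter VIII]{Bru}; see also \cite[Sections 1--3]{G-S}).
\begin{enumerate}
\item[(B1)] We have $(M^{(i)},M^{(j)},M^{(l)})\subset M^{(i+j+l+1)}$. The associator induces an alternating trilinear product $[a,b,c]$ on the $\F_3$-space $\gr M=\bigoplus M^{(i)}/M^{(i+1)}$. This algebra is generated by $M/M^{(1)}$, and each map $c\mapsto[a,b,c]$ is a derivation of it.
\item[(B2)] (Bruck--Slaby) If $M$ is generated by $k\ge2$ elements, then $M^{(k-1)}=1$.
\end{enumerate}
In particular, $\log_3|\bar Q(k+1,3)|=\dim\gr M_k$.

\subsection{An example}
Let $V$ be a finite dimensional vector space in characteristic $3$, with a fixed basis whose elements we call \emph{letters}. Let $\Lambda$ be the exterior algebra on the symbols $x=x^{(0)},x^{(1)},x^{(2)},\ldots$, where $x$ runs over the letters. It has an even derivation $a\mapsto a'$ with $(x^{(i)})'=x^{(i+1)}$. The odd part of $\Lambda$ has the alternating product
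$$[a,b,c]=(abc)'.$$
Let $D(V)$ be the ternary subalgebra generated by $V$, and let $D_N(V)$ be its part of degree $N$.

Shestakov \cite{She} (see \cite[Section 2]{G-S}) defines a product on $\Lambda$ by $a\circ b=ab'-a'b$ if $a$ and $b$ are odd, and $a\circ b=ab$ if one of them is even. This product is commutative and alternative, and elements without constant term have cube $0$. Thus the elements with constant term $1$ form a commutative Moufang loop of exponent $3$.

\begin{lemma}[cf.\ \cite{G-S}]\label{lower}
Over $\F_3$, the subloop generated by the elements $1+x$, with $x$ a letter, has order at least $3^{\dim D(V)}$.
\end{lemma}

\begin{proof}
For odd $a,b,c$ we have $(a\circ b)\circ c-a\circ(b\circ c)=-(abc)'$. So, for homogeneous odd $a,b,c$, the loop associator of $1+a+\cdots$, $1+b+\cdots$, $1+c+\cdots$ is $1-(abc)'+\cdots$, where dots denote terms of higher degree. Filter the subloop by degree. Its $N$-th factor is an additive subgroup of $\Lambda^N$ which contains $D_N(V)$.
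\end{proof}

Dimensions do not change under extension of scalars, so from now on vector spaces are taken over an algebraic closure $\F$ of $\F_3$.

\subsection{Some identities}\label{ident}
To avoid signs, we write multilinear identities for a \emph{symmetric} ternary product $\{abc\}$. They are translated into identities for an alternating product as follows. In a monomial whose variables read $x_{\pi(1)},\ldots,x_{\pi(N)}$ from left to right, replace braces by brackets and multiply by the sign of $\pi$. All monomials have odd length, so this rule is well defined and takes consequences to consequences. It twists the action of the symmetric group $\Sigma_N$ by the sign.

For a set $S$ of variables put $\xi_S=\sum_{x\in S}\xi_x$, where the $\xi_x$ are commuting indeterminates. The \emph{symbol} $\varphi$ of a multilinear monomial, or of a formal product of such monomials in disjoint sets of variables, is the product of the forms $\xi_S$ over all pairs of braces, $S$ being the set of variables enclosed. We extend $\varphi$ linearly. By the Leibniz rule, the translation of a multilinear polynomial $f$ takes odd elements $a_1,\ldots,a_N\in\Lambda$ to the result of applying $\varphi(f)$ to $a_1\cdots a_N$, where $\xi_{x_\nu}$ differentiates the $\nu$-th factor. Hence the translation of $f$ is an identity of all the algebras $D(V)$ if and only if $\varphi(f)=0$.

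The product of a symmetric ternary algebra $L$ is a linear map $S^3L\to L$. Products written without braces are taken in the symmetric algebra of $L$. For $P\in S^2L$ put
\begin{gather*}
R_Pu=\{Pu\}\in L,\qquad W_{xy}(P)=\{Px\}y-\{Py\}x\in S^2L,\\
\omega(a,b,c,d)=\{abc\}d+\{abd\}c+\{acd\}b+\{bcd\}a\in S^2L .
\end{gather*}
We consider the identities
\begin{gather}
\{\omega(a,b,c,d)\,u\}=0,\tag{$J$}\\
\{p\,\W(qs)\}=\{q\,\W(ps)\},\qquad \W=W_{x_1y_1}\cdots W_{x_my_m},\quad m\ge1.\tag{$X_m$}
\end{gather}
The identity $(X_m)$ has $2m+3$ variables, and says that $\{p\,\W(qs)\}$ is symmetric in $p,q,s$. All these identities have symbol $0$, because $\varphi(\omega)=3(\xi_a+\xi_b+\xi_c+\xi_d)=0$ and $W_{xy}$ multiplies the symbol by $\xi_x-\xi_y$.

\begin{lemma}\label{five}
In five variables, the kernel of $\varphi$ is spanned by $(J)$ and $(X_1)$ with their variables permuted. Given $(X_1)$, the identity $(J)$ holds if and only if all the maps $R_P$ are derivations.
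\end{lemma}

\begin{proof}
The ten monomials $\{\{abc\}de\}$ correspond to the two-element subsets $\{d,e\}$. Their symbols span the linear forms with coefficient sum $0$, so the kernel has dimension $6$. The permuted copies of $(X_1)$ are the polytabloids of shape $(3,2)$. They span a Specht module of dimension $5$, and their coefficients add up to $0$. Both $(J)$ and the derivation identity
$$\{ab\{cde\}\}-\{\{abc\}de\}-\{c\{abd\}e\}-\{cd\{abe\}\}=0$$
lie in the kernel and have coefficient sum $1$ in $\F$. Either of them therefore spans the kernel together with the Specht module.
\end{proof}

\begin{lemma}\label{upper}
The algebra $\gr M_k$ satisfies the translations of $(J)$ and of all $(X_m)$.
\end{lemma}

\begin{proof}
By (B1) and Lemma \ref{five} it suffices to treat $(X_m)$. This is one monomial, antisymmetrized in the $m+1$ disjoint pairs $(p,q),(x_1,y_1),\ldots,(x_m,y_m)$. Its translation $f$ is therefore the full linearization of a monomial with $m+1$ brackets in only $m+2$ variables, of which $m+1$ occur twice. By (B2), this monomial vanishes on $M/M^{(1)}$ for every loop $M$. Polarizing, we see that $f$ vanishes on the generators of $\gr M_N$, where $N=2m+3$.

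We pass to arguments of higher degree by the argument known for groups as Higman's lemma. Let $g\in M_N$ be a product of iterated associators and their inverses corresponding to $f$. Then $g\in M_N^{(m+2)}$, and $g$ is killed by each endomorphism $\pi_\nu$ which sends the $\nu$-th generator to $1$ and fixes the others. So its class modulo $M_N^{(m+3)}$ is fixed by $\prod(1-\pi_\nu)$, and is a combination of monomials containing every generator. Divide $g$ by the corresponding product of associators and repeat. Since $M_N$ is nilpotent, this expresses $g$ as a product of iterated associators, each having at least $m+2$ brackets and containing every generator.

Now substitute elements of $M_k^{(i_1)},\ldots,M_k^{(i_N)}$ for the generators. By (B1), the value of $g$ lies in $M_k^{(i_1+\cdots+i_N+m+2)}$. This says that $f$ vanishes on the classes of these elements.
\end{proof}

Let $A(V)=\bigoplus A_N(V)$ be the free alternating ternary algebra on $V$ subject to the translations of $(J)$ and all $(X_m)$. It maps onto $D(V)$. For $\dim V=k$, Lemmas \ref{lower} and \ref{upper} give
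\begin{equation}\label{bounds}
\dim D(V)\ \le\ \log_3|\bar Q(k+1,3)|\ \le\ \dim A(V).
\end{equation}

\section{The dimension of $D(V)$}\label{inv}

\subsection{Weyl filtrations}
We write $\Delta(\lambda)$ and $\nabla(\lambda)$ for the Weyl and dual Weyl modules of a general linear group. Both have the Schur function $s_\lambda$ as their character. A Weyl (respectively, good) filtration is one with factors $\Delta(\lambda)$ (respectively, $\nabla(\lambda)$). We use the following standard facts.
\begin{enumerate}
\item[(G1)] $\Ext^1(\Delta(\lambda),\nabla(\mu))=0$, and $\Hom(\Delta(\lambda),\nabla(\mu))=0$ for $\lambda\ne\mu$. A vector of $\nabla(\lambda)$ fixed by the upper unitriangular group has weight $\lambda$ \cite[II.2, II.4]{Jan}.
\item[(G2)] For a polynomial module $X$, let $O_hX$ be the largest submodule whose weights have all coordinates $\le h$. The functor $O_h$ is exact on modules with a good filtration. Also, $O_h\nabla(\lambda)$ is $\nabla(\lambda)$ if $\lambda_1\le h$ and is $0$ otherwise \cite[II.A]{Jan}.
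\item[(G3)] As a module for $GL(V)\times GL(E)$, the space $\Lambda^N(V\otimes E)$ has a filtration with factors $\Delta_V(\lambda^{T})\otimes\nabla_E(\lambda)$, one for each partition $\lambda$ of $N$. Here $\lambda^T$ is the conjugate partition \cite{A-B-W}.
\end{enumerate}

\begin{lemma}\label{det}
Let $\dim V=N$, and let $f\colon X\to Y$ be a homomorphism of finite dimensional polynomial $GL(V)$-modules of degree $N$. Suppose that
\begin{enumerate}
\item[(i)] $f$ is bijective on every weight space other than that of weight $(1^N)$;
\item[(ii)] $Y$ has a Weyl filtration without the factor $\Delta(1^N)=\det$;
\item[(iii)] $\det$ is not a quotient of $X$.
\end{enumerate}
Then $f$ is an isomorphism.
\end{lemma}

\begin{proof}
All composition factors of the kernel and cokernel are $\det=\nabla(1^N)$. By (G1) we have $\Hom(Y,\det)=0$, so $f$ is onto. Also $\Ext^1(Y,\det)=0$, so every homomorphism $\ker f\to\det$ extends to $X$. Hence $\ker f=0$.
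\end{proof}

For a module $X(V)$ of degree $N$ which is natural in $V$, we denote by $X^\circ$ its multilinear part, that is, its $(1^N)$ weight space for $\dim V=N$. For a $\Sigma_N$-module $B$ we put $B[V]=B\otimes_{\Sigma_N}V^{\otimes N}$. This is right exact in $B$. A module defined by multilinear relations, such as $A_N(V)$, satisfies $X(V)=X^\circ[V]$.

\subsection{An algebra of invariants}
Let $K\subset\Lambda$ be the algebra of invariants of the group $U$ of substitutions
$$x^{(i)}\mapsto x^{(i)}+t_ix\qquad(i\ge1),$$
where the scalars $t_i$ do not depend on the letter $x$. We call a factor $x^{(i)}$ \emph{derived} if its order $i$ is positive. Rescaling all the factors of one order normalizes $U$, so $K$ is graded by the number of factors of each order. Let $K_{N,d}$ be the part with $N$ factors whose orders add up to $d$.

\begin{lemma}\label{char}
If $N\ge2d$ and $\dim V=k$, then
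$$\dim K_{N,d}=[z^Nq^d]\ \prod_{i\ge1}(1-q^i)\prod_{i\ge0}(1+zq^i)^k .$$
If also $d\ge1$, the part of $K_{N,d}$ with any given number of derived factors has a Weyl filtration without the factor $\Delta(1^N)$.
\end{lemma}

\begin{proof}
Let $E$ have the basis $\varepsilon_0,\ldots,\varepsilon_d$. Write $x^{(i)}=x\otimes\varepsilon_i$ and $X=\Lambda^N(V\otimes E)$. We find the invariants of degree $h$ in $\varepsilon_0$. Apply (G2) to $GL(E)$. By (G3), $O_hX$ is filtered by the modules $\Delta_V(\lambda^T)\otimes\nabla_E(\lambda)$ with $\lambda_1\le h$, and $X/O_hX$ by those with $\lambda_1>h$.

Every element of $O_hX$ of degree $h$ in $\varepsilon_0$ is invariant, since this degree cannot be raised. On the other hand, the invariants of degree $h$ in $\nabla_E(\lambda)$ form a module for $GL_1\times GL_d$. If it is nonzero, it contains a nonzero vector fixed by the whole upper unitriangular group, and then $\lambda_1=h$ by (G1). So $X/O_hX$ has no invariants of degree $h$, and the invariants in question are exactly the part of $O_hX$ of degree $h$. Only the partitions $\lambda=(h,\mu)$ contribute to that part, and the part of degree $h$ of $\nabla_E(h,\mu)$ has character $s_\mu$ for $GL_d$.

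Thus $K_{N,d}$ has Weyl factors $\Delta((N-|\mu|,\mu)^T)$ with multiplicities $[q^d]s_\mu(y)$, where $y=(q,q^2,\ldots)$ and $|\mu|$ is the number of derived factors. A nonzero multiplicity requires $|\mu|\le d$, in which case $(N-|\mu|,\mu)$ is indeed a partition. For $d\ge1$ it also requires $\mu\neq\emptyset$. This proves the second assertion.

For the first we use the expansion of the dual Jacobi--Trudi determinant along its first row and the skew Cauchy identity \cite[I.5]{Mac}:
\begin{gather*}
s_{(h,\mu)^T}(v)=\sum_{j\ge0}(-1)^je_{h+j}(v)\,s_{\mu^T/(j)}(v),\\
\sum_\mu s_\mu(y)\,s_{\mu^T/(j)}(v)=e_j(y)\prod_{a,i}(1+v_ay_i).
\end{gather*}
They show that the character of $K_{N,d}$ is the part of degree $N$ in $v$ and degree $d$ in $q$ of
$$\sum_j(-1)^je_j(y)\cdot\prod_a(1+v_a)\cdot\prod_{a,i}(1+v_ay_i).$$
Now put $v_1=\cdots=v_k=z$.
\end{proof}

Let $\tilde K$ be the algebra generated by the anticommuting letters and by central symbols $\beta_i(a,b)$, $i\ge1$, which are bilinear and symmetric in $a,b\in V$, subject to
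\begin{equation}\label{pl}
\beta_i(a,b)c+\beta_i(b,c)a+\beta_i(c,a)b=0 .
\end{equation}
There is a homomorphism $\tilde K\to K$ with $\beta_i(a,b)\mapsto a^{(i)}b+b^{(i)}a$, and we grade $\tilde K$ accordingly. In a product of generators, a letter standing outside the symbols $\beta_i$ is called \emph{free}.

\begin{lemma}\label{pres}
If $N\ge2d+2$, then $\tilde K_{N,d}\to K_{N,d}$ is an isomorphism. In particular, $K_{N,d}=K_{N,d}^\circ[V]$.
\end{lemma}

\begin{proof}
The case $d=0$ is trivial. Let $d\ge1$ and use induction on $N$. A weight involves at most $N$ letters, so we may assume $\dim V=N$. Consider a weight in which some letter $a$ occurs $l\ge2$ times, and let $V_0$ be spanned by the other letters.

Every product has at least two free letters, so a nonzero product has a free letter $c\ne a$. By \eqref{pl}, $\beta_i(a,a)c=\beta_i(a,c)a$. The weight space is therefore spanned by products of two types:
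$$\text{(I)}\ \ \beta_{i_1}(a,b_1)\cdots\beta_{i_l}(a,b_l)\,g,\qquad
\text{(II)}\ \ a\,\beta_{i_2}(a,b_2)\cdots\beta_{i_l}(a,b_l)\,g .$$
Here $g$ and the $b_\nu$ do not involve $a$, and in type (II) we put $i_1=0$. The factor $g$ has a free letter $c$, and
$$\beta_i(a,b)c=-\beta_i(a,c)b-\beta_i(b,c)a .$$
The last term contributes $0$ in type (II), and a product of type (II) in type (I). We consider type (I) modulo type (II). Then products of both types are alternating in the $b_\nu$ and the free letters of $g$ taken together. In particular they vanish if two of the $i_\nu$ coincide.

Fix $i_1<\cdots<i_l$, with sum $i$. Every product in $\tilde K_{N-l,d-i}(V_0)$ has at least
$$(N-l)-2(d-i)\ge2+2i-l$$
free letters. This bound is at least $2$, and it exceeds the number of the $b_\nu$. It follows that our product is a well defined linear function of
$$\bar g=\Bigl(\prod b_\nu\Bigr)g\in\tilde K_{N-l,d-i}(V_0),$$
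because the free letter involved in a relation \eqref{pl} can always be kept in $g$. By induction, the space on the right is $K_{N-l,d-i}(V_0)$. Put $\alpha=a^{(i_1)}\cdots a^{(i_l)}$. The image of the product in $\Lambda$ is $\pm\alpha\bar g$ in type (II), and $\pm\alpha\bar g$ plus a multiple of $a$ in type (I). This proves injectivity on the weight space.

For surjectivity, write an invariant of this weight as $\sum\alpha g_\alpha$, with $g_\alpha$ not involving $a$ or its derivatives. Reduction modulo $a$ shows that the $g_\alpha$ with $i_1>0$ are invariant, so we can remove these terms using products of type (I). The remaining $\alpha$ are invariant. Hence so are their coefficients, and these terms come from products of type (II).

Finally, a multilinear product containing $\beta_i(a,b)$ is fixed by the transposition of $a$ and $b$. So $\det$ is not a quotient of $\tilde K_{N,d}$, and Lemmas \ref{det} and \ref{char} give the isomorphism. The last assertion holds because $\tilde K$ is defined by multilinear relations.
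\end{proof}

\subsection{$D(V)$ and the invariants}

\begin{lemma}\label{model}
Let $N=2d+3$. Then $\dim D_N(V)=\dim K_{N,d}$ and $D_N(V)=D_N^\circ[V]$. If $d\ge1$, then $D_N(V)$ has a Weyl filtration without the factor $\Delta(1^N)$.
\end{lemma}

\begin{proof}
Let $C=\bigoplus C_N$ be the span of the products $abc$ with $a,b,c\in D(V)$. Antisymmetrization embeds $\Lambda^N$ in $V^{\otimes N}\otimes\F[\xi_1,\ldots,\xi_N]$, where the derivation becomes multiplication by $\sum\xi_\nu$. So the derivation is an isomorphism $C_N\to D_N(V)$. The \emph{initial form} of an element of $\Lambda$ is its nonzero component with the fewest derived factors. We claim that the initial forms of $C_N$ span $K_{N,d}$.

Adjoin a central invertible differential variable $\theta$, and put $\partial f=\theta^{-1}f'$. The homomorphism $\rho$ with $\rho(x^{(i)})=\partial^i(\theta^{-1}x)$ satisfies $\rho(f')=\partial\rho(f)$. Since $(\theta^3)'=0$, induction shows that $\rho$ is multiplication by $\theta^{-3j-1}$ on $D_{2j+1}(V)$ and by $\theta^{-3d-3}$ on $C_N$. Now specialize $\theta=1$ and $\theta^{(i)}=-t_i$, with the $t_i$ indeterminates. Then $\rho$ fixes $C_N$, and
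$$\rho(x^{(i)})=x^{(i)}+t_ix+\cdots,$$
where the omitted terms have total degree at least $2$ in the $t$'s and the derived factors. The terms of lowest degree in $\rho(f)=f$ show that the initial form of $f\in C_N$ is $U$-invariant.

Conversely, for $a,b,p,q\in D(V)$ we have
$$ab(p'q+q'p)=(abp)'q+(abq)'p,$$
so multiplication by $p'q+q'p$ preserves $C$. Let $i\ge2$, let $a,b,c_1,\ldots,c_{2i-2}$ be letters, and let $R$ be the composite of the $i-1$ operators $u\mapsto(c_{2\nu-1}c_{2\nu}u)'$. Then multiplication by
$$\Omega_i=(Ra)'b+b'(Ra)+(Rb)'a+a'(Rb)$$
preserves $C$. Every term of $\Omega_i$ has a derived factor. The terms in which neither $a$ nor $b$ is derived cancel, since $ab+ba=0$. So the part of $\Omega_i$ with exactly one derived factor is
$$c_1\cdots c_{2i-2}\,(a^{(i)}b+b^{(i)}a).$$
Put $\Omega_1=a'b+b'a$. By Lemma \ref{pres}, $K_{N,d}$ is spanned by the images of products of symbols $\beta_{i_1},\ldots,\beta_{i_l}$ and $3+\sum(2i_\nu-2)$ letters. Each nonzero such image is the initial form of a product of $\Omega_{i_1},\ldots,\Omega_{i_l}$ and three letters. This proves the claim.

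Thus $D_N(V)$ has a natural filtration with associated graded module $K_{N,d}$. This gives its dimension and, by Lemma \ref{char}, its Weyl filtration. By right exactness and Lemma \ref{pres},
$$\dim D_N^\circ[V]\le\dim K_{N,d}^\circ[V]=\dim K_{N,d}=\dim D_N(V).$$
So the natural surjection $D_N^\circ[V]\to D_N(V)$ is an isomorphism.
\end{proof}

\section{$\bar Q(k+1,3)$ has $3^{\delta(k)}$ elements}\label{proof}

We now show that the two bounds in \eqref{bounds} agree.

\begin{theorem}\label{iso}
The homomorphism $A(V)\to D(V)$ is an isomorphism.
\end{theorem}

We return to the symmetric notation of Section \ref{ident}. Let $L$ be the free symmetric ternary algebra on countably many variables subject to $(J)$ and all $(X_m)$. The kernel $H$ of its product $S^3L\to L$ is spanned by the elements
\begin{equation}\label{H}
\omega(a,b,c,d)\,u\qquad\text{and}\qquad p\,\W(qs)-q\,\W(ps),
\end{equation}
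with all arguments in $L$. For $r\ge3$ put
$$B_r=S^rL/(H\cdot S^{r-3}L),$$
and let $B_r(I)$ be the part which is multilinear in a finite set $I$ of variables. The symbol $\varphi$ is well defined on $B_r(I)$. We identify $B_3$ with the part of $L$ of degree $\ge3$ by dropping the outer braces, which only divides the symbol by $\xi_I$.

\begin{lemma}\label{key}
The symbol is injective on $B_r(I)$ for all $r\ge3$ and all $I$.
\end{lemma}

The case $r=3$ says that $A_N^\circ=D_N^\circ$. By Lemma \ref{model} this gives
$$A_N(V)=A_N^\circ[V]=D_N^\circ[V]=D_N(V),$$
so Theorem \ref{iso} follows from the lemma.

\begin{proof}[Proof of Lemma \ref{key}]
We use induction on $N=|I|$, for all $r$ at once. Choose $w\in I$ and put $I'=I\setminus\{w\}$.

\smallskip\noindent\textbf{Step 1: the case $r\ge4$.}
The space $B_r(I)$ is spanned by the elements
$$g\cdot R_{P_1}\cdots R_{P_l}w,\qquad g\in S^{r-1}L,\quad P_\nu\in S^2L .$$
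Let $F_i$ be the span of those with $l\le i$, and let $F_{-1}=0$. By $(X_1)$,
$$dc\{abu\}-db\{acu\}=d\,W_{bc}(au)\equiv u\,W_{bc}(ad)\pmod H .$$
Apply this with $u$ containing $w$. It shows that $g\cdot R_{P_1}\cdots R_{P_i}w$ does not change modulo $F_{i-1}$ if we exchange a factor of $g$ with a factor of $P_1$, or a factor of $P_\nu$ with a factor of $P_{\nu+1}$. We obtain a surjection
$$\sigma_i\colon (S^{r-1+2i}L)(I')\to F_i/F_{i-1},\qquad gP_1\cdots P_i\mapsto g\cdot R_{P_1}\cdots R_{P_i}w .$$
It kills the multiples of $H$, since $r-1\ge3$ and an element of $H$ can be placed in $g$. So $\sigma_i$ factors through $B_{r-1+2i}(I')$.

Symbols of elements of $F_i$ have degree at most $i$ in $\xi_w$, and the coefficient of $\xi_w^i$ in the symbol of $\sigma_i(b)$ is $\varphi(b)$. By induction, an element of $F_i$ with symbol $0$ therefore lies in $F_{i-1}$. Descending on $i$, we find that it is $0$.

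\smallskip\noindent\textbf{Step 2: the same filtration for $r=3$.}
The case $N=3$ is trivial and the case $N=5$ is Lemma \ref{five}, so let $N\ge7$ be odd. Let $T$ be the space spanned by all multilinear monomials in $I$, subject only to the symmetry of the product. We use the following subspaces of $T$:
\begin{itemize}
\item $Z$ is the kernel of the symbol;
\item $Z_0\subset Z$ consists of the consequences of $(J)$ and the $(X_m)$;
\item $Z^-\subset Z_0$ consists of the consequences of those of these identities which have fewer than $N$ variables;
\item $Y_w\subset Z_0$ is spanned by the copies of the identity $(X_m)$ with $2m+3=N$ in which $w$ takes the place of $q$;
\item $T_w$ is spanned by the monomials $\{Pw\}$.
\end{itemize}
We have to prove that $Z=Z_0$. In this step we show that
\begin{equation}\label{step2}
Z\subset T_w+Y_w+Z^- .
\end{equation}

Work in $T/(Y_w+Z^-)$, which is a quotient of $(S^3L)(I)$. Define $F_i$ and $\sigma_i$ as in Step 1; their construction uses only $(X_1)$. If $\sigma_i$ kills the multiples of $H$ for all $i\ge1$, then the descent of Step 1 puts the image of $Z$ in $F_0$, which is \eqref{step2}.

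A multiple of $\omega$ is killed by taking $g=\omega$. Consider a multiple of the second element in \eqref{H}, with $\W$ of length $m$. As $i\ge1$, we may write it as
$$\bigl(p\,\W(qs)-q\,\W(ps)\bigr)f\,P_2\cdots P_i,\qquad f\in L .$$
Put $u=R_{P_2}\cdots R_{P_i}w$. The image under $\sigma_i$ is represented by
\begin{align*}
\W(qs)\{pfu\}-\W(ps)\{qfu\}&=s\,\W\bigl(\{fup\}q-\{fuq\}p\bigr)\\
&=s\,\W W_{pq}(fu)=u\,\W W_{pq}(fs),
\end{align*}
which lies in $F_{i-1}$. The first equality uses $(X_m)$, which has fewer than $N$ variables. The last uses $(X_{m+1})$. If that identity has $N$ variables, then all its arguments are variables and $u=w$, so the relation used belongs to $Y_w$. This proves \eqref{step2}.

\smallskip\noindent\textbf{Step 3: $\Sigma_N$ acts trivially on $Z/Z_0$.}
A monomial is a tree whose inner vertices have valency $4$ and whose $N+1$ ends are labelled by $I$ and a root $o$. Orient its inner edges towards the root, and agree that reversing an inner edge changes the sign of the tree. Then $\Sigma_{N+1}$ acts on $T$ by permuting all the labels.

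With the outer braces dropped, the symbol of a tree is the product of the forms $\xi_S$ over its inner edges, where $S$ is the set of labels behind the edge. Put $\xi_o=-\xi_I$. Complementary sets of labels then give opposite forms, so the symbol is $\Sigma_{N+1}$-equivariant and $Z$ is invariant. By induction, $Z^-$ is spanned by the elements obtained by taking a combination of trees with fewer than $N+1$ ends and with symbol $0$, and attaching trees at its ends. So $Z^-$ is invariant too.

Let $\tau=\tau_w$ be the transposition of $o$ and $w$. It fixes $T_w$ pointwise, and
\begin{equation}\label{tau}
\tau(R_PR_{P'}w)=-R_{P'}R_Pw .
\end{equation}
We claim that $\tau y\equiv-y$ for $y\in Y_w$, where $\equiv$ now means equality modulo $Z^-$. A spanning element of $Y_w$ has the form $y=t_s-t_w$, where
$$t_s=s\,\W W_{pq}(fw),\qquad t_f=f\,\W W_{pq}(sw),\qquad t_w=w\,\W W_{pq}(fs),$$
and $\W$ has length $m=(N-5)/2\ge1$. The identity $(X_m)$ has $N-2$ variables, and it gives two expressions for $t_s$:
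\begin{align}
t_s&\equiv q\,\W(\{fwp\}s)-p\,\W(\{fwq\}s),\label{ta}\\
t_s&\equiv\bigl(R_{\W(qs)}R_{pf}-R_{\W(ps)}R_{qf}\bigr)w.\label{tb}
\end{align}
Add \eqref{ta} over the cyclic permutations of $s,f,w$. Since $\W$ kills $\omega$ by $(J)$, we get
$$t_s+t_f+t_w\equiv-q\,\W(\{sfw\}p)+p\,\W(\{sfw\}q)\equiv0 .$$
Hence $y\equiv2t_s+t_f=t_f-t_s$.

The maps $R_P$ are derivations, so $[R_P,R_{pf}]=R_{\{Pp\}f+p\{Pf\}}$. By \eqref{tau} and \eqref{tb}, it follows that $(1+\tau)t_s\equiv R_Gw$, where
\begin{align*}
G&=\{p\,\W(qs)\}f+p\{f\,\W(qs)\}-\{q\,\W(ps)\}f-q\{f\,\W(ps)\}\\
&=p\{q\,\W(fs)\}-q\{p\,\W(fs)\}
\end{align*}
by $(X_m)$. This is symmetric in $f$ and $s$, so $(1+\tau)(t_f-t_s)\equiv0$. The claim follows.

From \eqref{step2} we now get $(1-\tau_w)Z\subset Y_w+Z^-\subset Z_0$ for every $w\in I$. The $\tau_w$ generate $\Sigma_{N+1}$, and $Z$ is invariant. Using $1-\tau_w\pi=(1-\pi)+(1-\tau_w)\pi$, we conclude that $(1-\pi)Z\subset Z_0$ for all $\pi\in\Sigma_{N+1}$.

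\smallskip\noindent\textbf{Step 4: $Z=Z_0$.}
Translated to the alternating product, Step 3 says that the kernel of $A_N^\circ\to D_N^\circ$ is a sum of sign representations. By right exactness and Lemma \ref{model}, the kernel of the surjection $A_N(V)\to D_N(V)$ is a quotient of a sum of copies of $\Lambda^NV$. Take $\dim V=N$. Then condition (i) of Lemma \ref{det} holds, and condition (ii) holds by Lemma \ref{model}.

Suppose that (iii) fails. Then there is a nonzero $\Sigma_N$-invariant linear function on the multilinear part of $L$. This means that the free symmetric algebra with our identities on a single generator $x$ is nonzero in degree $N$. But put $z=\{xxx\}$. Then $\omega(x,x,x,x)=zx$, so $\{zxu\}=0$ for all $u$ by $(J)$. The derivation identity gives $\{zzz\}=3\{\{zzx\}xx\}=0$. So this algebra is spanned by $x$ and $z$, a contradiction. Lemma \ref{det} now shows that $Z=Z_0$, and the induction is complete.
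\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\dim V=k$. By \eqref{bounds}, Theorem \ref{iso}, and Lemmas \ref{model} and \ref{char},
$$\log_3|\bar Q(k+1,3)|=\dim D(V)=k+\sum_{d\ge0}[z^{2d+3}q^d]\ \prod_{i\ge1}(1-q^i)\prod_{i\ge0}(1+zq^i)^k .$$
Substitute $z=t^{-1}$ and $q=t^2$. The sum becomes the coefficient of $t^{-3}$ in
$$(1+t^{-1})^k\prod_{i\ge1}(1-t^{2i})(1+t^{2i-1})^k,$$
and multiplication by $t^k$ gives the stated formula.
\end{proof}

The subloop in Lemma \ref{lower} is a quotient of $M_k$, and we now know that its order is at least $|M_k|$. So the two loops are isomorphic, and we have a concrete description of the kei.

\begin{corollary}
Let $V$ have the basis $x_1,\ldots,x_k$ over $\F_3$. Then $\bar Q(k+1,3)$ is isomorphic to the kei generated by $1,\,1+x_1,\ldots,1+x_k$ in $\Lambda$ under the operation $a*b=(a\circ b)^{-1}$, the inverse being taken for $\circ$. In particular, every $M_k$ embeds in the loop of units of a commutative alternative algebra.
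\end{corollary}

This disproves Conjecture 1.2 of \cite{G-S}. It also answers the problem of Smith, quoted there, which asks for a faithful exterior algebra representation of $M_k$.

Finally, the kei of a link with $b$ bridges is generated by $b$ elements, which gives a sharp bound for the invariant of $3$-moves.

\begin{corollary}
The third Burnside kei of a $b$-bridge link has at most $3^{\delta(b-1)}$ elements. Equality holds for the trivial link of $b$ components.
\end{corollary}

\end{document}
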